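\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LY}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PF}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Central limit theorems, Lee-Yang zeros,\\ and random height functions}
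\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Lee-Yang theorem for random surfaces. Let $h$ be a random height
function on a graph, with a convex interaction that confines each increment
to a bounded interval, and suppose that the cycles of the graph are
generated by short ones, as in any simply connected piece of a planar
lattice. Then the generating function of a height difference $X$ has no
zeros in a sector around the positive real axis. The angle does not depend
on the size of the graph, the boundary condition, or the shape of the
interaction. It follows that $X$ satisfies a central limit theorem (CLT) and
a local CLT, with errors of optimal order, as soon as $\Var(X)\to\infty$: a
surface of this kind that delocalizes has Gaussian heights. This applies to
random Lipschitz functions, to the six-vertex model with
$\mathsf a,\mathsf b\le\mathsf c$, and to the translation invariant pure
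phases of non-integer slope of every such model on $\Z^2$. We also treat
real-valued heights, potentials growing faster than quadratically, and the
number of particles in an interval of a chain of repelling fermions.
\end{abstract}

\section{Introduction}\label{intro}

We study the fluctuations of a random surface, described by a height
function $h:V\to\Z$ on a large connected graph $G=(V,E)$. The height is
fixed to be $0$ at a root vertex $o$, and $h$ is chosen with probability
proportional to
\begin{equation}\label{Wdef}
 W(h):=\prod_{e\in E}w_e(\nabla_eh),
\end{equation}
where $\nabla_eh$ is the increment of $h$ along the (arbitrarily oriented)
edge $e$. The law of the height $X=h(x)$ at a vertex $x$ is encoded in the
Laurent polynomial
\begin{equation}\label{Pdef}
 P(z):=\sum_hW(h)\,z^{h(x)},
\end{equation}
which we call a {\it height-counting polynomial}. We assume that each $w_e$
is log-concave, that is, that the interaction $-\log w_e$ is convex, and
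that $w_e$ is supported in an interval of finite length $r_e$. The weights
need not be even, and they may vary from edge to edge.

For instance, if every $w_e$ is the indicator function of $\{-1,0,1\}$ then
$P$ counts the Lipschitz functions on $G$ by their value at $x$. In
statistical mechanics $G$ is typically a finite piece $\Lambda$ of a planar
lattice, with the exterior of $\Lambda$ contracted to the root, and a
boundary condition is absorbed into the weights of the edges at the root.
Dimer models, square ice and the loop $O(2)$ model are of this form.

Such a surface is {\it delocalized} if $\sigma^2:=\Var(X)$ diverges as
$\Lambda$ grows. Delocalized surfaces in two dimensions are expected to be
Gaussian at large scales, whatever the interaction; see
\cite{BLL,Sheffield}. The most basic form of this prediction is a central
limit theorem (CLT),
\begin{equation}\label{CLT}
 d(X):=\sup_{t\in\R}\bigl|\Prob\{X\le\mu+t\sigma\}-\Phi(t)\bigr|\to0,
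\end{equation}
where $\mu=\E X$ and $\Phi$ is the standard normal distribution function. A
local CLT (LCLT) asks further that
\begin{equation}\label{LCLT}
 d_{\rm loc}(X):=\sup_{m\in\Z}\Bigl|\Prob\{X=m\}
 -\frac{e^{-(m-\mu)^2/2\sigma^2}}{\sqrt{2\pi}\,\sigma}\Bigr|=o(1/\sigma).
\end{equation}

Delocalization has been established for many models
\cite{Sheffield,MP,GM,Lammers,DKMO,GL}. The proofs of Gaussian behavior
known to us use special features of the model. They include exact
solvability for dimers \cite{Kenyon}, a small parameter for weakly
interacting dimers \cite{GMT} and for the discrete Gaussian model
\cite{BPR}, and uniform convexity for real-valued heights \cite{NS,GOS}.
Closest to our setting are Wu's CLT for square ice \cite{Wu} and the theorem
of Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} for the
six-vertex model with $-1\le\Delta\le-1/2$, both at zero slope. Most of
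these works prove convergence to the Gaussian free field, which we do not
address. Our aim is to prove \eqref{CLT} and \eqref{LCLT} for the whole
class \eqref{Wdef}, with no small parameter, symmetry or translation
invariance.

We follow the route through the zeros of $P$, which goes back to Harper
\cite{Harper} and to Iagolnitzer and Souillard \cite{IS}. Lebowitz, Pittel,
Ruelle and Speer \cite{LPRS} developed it into general criteria for a CLT
and an LCLT, and Michelen and Sahasrabudhe \cite{MS} showed that when a
sector around the positive axis is free of zeros, $\sigma\to\infty$ suffices
for a CLT. This suits random surfaces, whose variance typically grows only
logarithmically. What is needed is a theorem locating the zeros. Theorems of
Lee-Yang type, from \cite{LY,HL} to \cite{Wagner,SS}, supply this for
magnetizations and for numbers of occupied edges. We know of none that
covers the polynomials \eqref{Pdef} outside special cases.

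Our main observation is the following. If $h$ and $h'$ are independent
samples then $h-h'$ is a mixture of sums $\sum_j\pm f_j$, with independent
fair signs and uniformly bounded functions $f_j$. By itself this gives no
CLT, since the number of terms is random. But it shows that
$|P(e^{it})|^2$ is a positive combination of products of cosines, and so is
positive for small $t$. The same holds on every circle $|z|=\rho$, and we
obtain a zero-free sector.

The ingredients of this decomposition have a history. Comparing two copies
with a fixed sum is the basis of Sheffield's cluster swapping
\cite{Sheffield}. The edges at which a surface can be reflected in a given
level come from cluster algorithms \cite{Evertz}, and are used in
\cite{CP,Lammers}. Exploring a surface until it meets one of two levels is a
discrete form of the construction of \cite{ASW} for the free field, and for
certain symmetric lattice models the height is known to be a random walk
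with a random number of steps; see, for example, \cite{GL}. The topological
step is an argument of Tim\'ar \cite{Timar}.

Our bounds depend on one parameter. We say that the model has {\it mesh at
most $D$} if $r_e\le D$ for all $e$ and the cycle space of $G$ is spanned by
cycles $\gamma$ with $\sum_{e\in\gamma}r_e\le2D$. For a planar graph with
$r_e\le r$ and with at most $k\ge2$ edges on each bounded face one may take
$D=kr/2$. Put
\begin{equation}\label{elldef}
 \ell:=\lfloor D/2\rfloor+1.
\end{equation}
The main results are as follows.

\smallskip\noindent
1. $P(z)$ has no zeros in the sector $|\arg z|<\pi/(2\ell)$, and there is a
multivariate version with a complex field at each vertex
(Theorem~\ref{main}).

\smallskip\noindent
2. $d(X)\le19\ell/\sigma$ and $d_{\rm loc}(X)\le C\ell/\sigma^2$, with $C$
an absolute constant. Thus in a family of bounded mesh the CLT and the LCLT
hold if $\sigma\to\infty$, and the CLT holds only then
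(Theorem~\ref{heightclt}).

\smallskip\noindent
3. Both limit theorems hold for the loop $O(2)$ model with edge weight in
$[1/\sqrt2,1]$ and for the six-vertex model with
$\mathsf a,\mathsf b\le\mathsf c\le\mathsf a+\mathsf b$, under flat boundary
conditions. They also hold in every translation invariant pure phase of
non-integer slope of every translation invariant nearest-neighbor model
\eqref{Wdef} on $\Z^2$ (Section~\ref{applications}).

\smallskip\noindent
4. Statements 1 and 2 extend to real-valued heights, and to the number of
particles in an interval for lattice fermions with nearest-neighbor
repulsion. A CLT also holds for the real-valued $|\nabla h|^p$ model on
$\Z^2$ for every $p>2$ (Section~\ref{further}).

\smallskip
The method does not determine the variance. It also does not reach
unbounded increments with quadratic or slower growth of the potential, as in
the discrete Gaussian and solid-on-solid models, or graphs with long
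essential cycles, such as a large torus.

The paper is organized as follows. Sections~\ref{clt} and \ref{lclt} derive
a CLT and an LCLT from information on the zeros, in the form in which we
shall have it. Section~\ref{zeros}, which can be read independently, locates
the zeros of height-counting polynomials. Sections~\ref{applications} and
\ref{further} contain the applications, and Appendix~\ref{app} collects two
facts about log-concavity. Throughout, $c$ and $C$ denote positive absolute
constants which may change from line to line, and we assume that $\sigma>0$.

\section{A central limit theorem}\label{clt}

In this section $X$ is any bounded real random variable, and
$F(\zeta):=\E e^{\zeta X}$.

\begin{Definition}
We write $X\in\LY(\delta)$ if, for every $s\in\R$, the function
$t\mapsto|F(s+it)|$ is strictly positive and nonincreasing on $[0,\delta)$.
\end{Definition}

Michelen and Sahasrabudhe \cite{MS} deduce monotonicity of this kind from
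the absence of zeros and use it to prove their CLT. For us it comes directly
from Theorem~\ref{main}, and we include a short argument with an explicit
constant.

\begin{Theorem}\label{cltthm}
If $X\in\LY(\delta)$ then $d(X)\le29/(\delta\sigma)$.
\end{Theorem}

\begin{Remark}\label{standard}
Let $X\in\LY(\delta)$. Then $K:=\log F$, with $K(0)=0$, is analytic in the
strip $|\Im\zeta|<\delta$, and $\kappa_n:=K^{(n)}(0)$ is the $n$th cumulant
of $X$. For real $s$ the {\it tilted} law, with density $e^{sX}/F(s)$,
belongs to $\LY(\delta)$ and has cumulants $K^{(n)}(s)$. Finally, by
Hurwitz's theorem, $\LY(\delta)$ is closed under convergence in distribution
of uniformly bounded random variables.
\end{Remark}

\begin{Lemma}\label{cumulants}
If $X\in\LY(\delta)$ then
\begin{equation}\label{kappa}
 |\kappa_n|\le n!\,\sigma^2\delta^{2-n},\qquad n\ge2,
\end{equation}
and for real $t$ with $|t|\le\delta/8$,
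\begin{equation}\label{charfn}
 \bigl|\E e^{it(X-\mu)}-e^{-\sigma^2t^2/2}\bigr|
 \le\frac{2\sigma^2|t|^3}{\delta}\,e^{-\sigma^2t^2/4}.
\end{equation}
\end{Lemma}

\begin{proof}
Since $\partial_t\log|F(s+it)|=-\Im K'(s+it)$, we have $\Im K'\ge0$ in the
upper half of the strip. We now use the classical argument for typically
real functions \cite{Rog}. For $0<\rho<\delta$ and $n\ge1$,
\[
 \frac{\kappa_{n+1}\rho^n}{n!}
 =\frac2\pi\int_0^\pi\Im K'(\rho e^{i\theta})\,\sin n\theta\,d\theta.
\]
As $|\sin n\theta|\le n\sin\theta$ on $[0,\pi]$, comparison with the case
$n=1$ gives $|\kappa_{n+1}|\rho^n/n!\le n\sigma^2\rho$, and \eqref{kappa}
follows on letting $\rho\to\delta$. Summing the Taylor series we obtain
\begin{equation}\label{Kexp}
 K(\zeta)=\mu\zeta+\frac{\sigma^2\zeta^2}2+R(\zeta),\qquad
 |R(\zeta)|\le\frac{2\sigma^2|\zeta|^3}{\delta}\quad
 \text{for }|\zeta|\le\frac\delta2.
\end{equation}
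For $|t|\le\delta/8$ this gives $|R(it)|\le\sigma^2t^2/4$, and
\eqref{charfn} follows from $|e^R-1|\le|R|e^{|R|}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cltthm}]
The smoothing inequality \cite[Chapter XVI]{Feller} states that for $T>0$,
\[
 d(X)\le\frac1\pi\int_{-T}^T
 \bigl|\E e^{it(X-\mu)/\sigma}-e^{-t^2/2}\bigr|\frac{dt}{|t|}
 +\frac{24}{\pi\sqrt{2\pi}\,T}.
\]
Take $T=\delta\sigma/8$. By \eqref{charfn} and
$\int_\R t^2e^{-t^2/4}dt=4\sqrt\pi$, the right side is at most
$\bigl(8/\sqrt\pi+192/(\pi\sqrt{2\pi})\bigr)/(\delta\sigma)
<29/(\delta\sigma)$.
\end{proof}

\begin{Remark}\label{tails}
The expansion \eqref{Kexp} also gives estimates beyond the range of the CLT.
For $|t|\le\delta/8$ we have
$e^{-3\sigma^2t^2/4}\le|\E e^{itX}|\le e^{-\sigma^2t^2/4}$, and by
Chernoff's bound, for all $\lambda>0$,
\[
 \Prob\{|X-\mu|\ge\lambda\}\le
 2\exp\bigl(-\min\{\lambda^2/(3\sigma^2),\,\delta\lambda/16\}\bigr).
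\]
\end{Remark}

\section{A local central limit theorem}\label{lclt}

Now let $X$ be integer valued, with $p_m:=\Prob\{X=m\}$. A narrow zero-free
sector does not exclude periodic behavior of $p_m$, so another hypothesis is
needed.

\begin{Definition}
A nonnegative sequence $(p_m)_{m\in\Z}$ is {\it log-concave} if
\begin{equation}\label{lc}
 p_{i-1}\,p_{j+1}\le p_i\,p_j\qquad\text{whenever }i\le j.
\end{equation}
Equivalently, its support is an interval and $p_m^2\ge p_{m-1}p_{m+1}$ for
all $m$.
\end{Definition}

Bender \cite{Bender} showed that log-concavity upgrades a CLT to an LCLT.
Canfield's quantitative version \cite{Canfield}, used in \cite{LPRS}, would
give here an error of order $\sigma^{-3/2}$. By using the tilted laws we
obtain $\sigma^{-2}$, which is the true order for an asymmetric binomial
distribution.

\begin{Theorem}\label{lcltthm}
If $X\in\LY(\delta)$ with $\delta\le\pi$, and $(p_m)$ is log-concave, then
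$d_{\rm loc}(X)\le C/(\delta\sigma^2)$.
\end{Theorem}

Every log-concave law satisfies $\max_mp_m\le C/\sigma$
(Lemma~\ref{maxlemma}). The theorem is therefore immediate if
$\delta\sigma<1$, and we assume for the rest of this section that
$\delta\sigma\ge1$.

\begin{Lemma}\label{lip}
Under these hypotheses $|p_{m+j}-p_m|\le C(|j|+1/\delta)/\sigma^2$ for all
$m,j\in\Z$.
\end{Lemma}

\begin{proof}
Applying \eqref{kappa} with $n=3$ to the tilted laws gives
$|K'''(s)|\le6K''(s)/\delta$, and so
\begin{equation}\label{vartilt}
 e^{-6}\sigma^2\le K''(s)\le e^6\sigma^2,\qquad|s|\le\delta.
\end{equation}
The tilted probabilities $p^{(s)}_m=p_me^{sm-K(s)}$ are log-concave, hence
at most $C/\sigma$ for $|s|\le\delta$. Taking $s=\pm1/\sigma$, for which
$K(s)\le\mu s+C$, we find
\begin{equation}\label{ptail}
 p_m\le\frac C\sigma\,e^{-|m-\mu|/\sigma}.
\end{equation}

Suppose that $p_{m+1}<p_m$. Write $p_{m+1}=e^{-\lambda}p_m$ with
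$0<\lambda\le\infty$, and set $s=\frac12\min\{\lambda,\delta\}$. By
log-concavity $p^{(s)}_{j+1}\le e^{-s}p^{(s)}_j$ for $j\ge m$. Under the
tilted law conditioned on $X\ge m$, the variable $X-m$ is thus dominated by
a geometric variable of mean $1/(e^s-1)\le1/s$. Hence $K'(s)\le m+1/s$,
whereas $K'(s)\ge\mu+c\sigma^2s$ by \eqref{vartilt}. If $\sigma s\ge1$ it
follows that $(m-\mu)/\sigma\ge c\sigma s-1$, and \eqref{ptail} gives
\[
 p_m\le\frac C\sigma\,e^{-c\sigma s}\le\frac{C}{\sigma^2s}.
\]
If $\sigma s<1$ the same bound follows from $p_m\le C/\sigma$. So either
$\lambda\le\delta$ and $p_m-p_{m+1}\le\lambda p_m\le C/\sigma^2$, or else
$p_m\le\eta:=C/(\delta\sigma^2)$. The case $p_{m+1}>p_m$ is symmetric.
Therefore the sequence $\max\{p_m,\eta\}$ has increments at most
$C/\sigma^2$ in absolute value, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lcltthm}]
Fix a smooth even function $\psi:\R\to[0,1]$, supported in $[-1/8,1/8]$,
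with $\psi(0)=1$, and let
$k_j:=(2\pi)^{-1}\int\psi(t/\delta)e^{-itj}dt$. Then $\sum_jk_j=1$ and
$|k_j|\le C\delta(1+\delta|j|)^{-3}$. By Lemma~\ref{lip}, $p_m$ differs by
at most $C/(\delta\sigma^2)$ from
\[
 \sum_jk_jp_{m-j}=\frac1{2\pi}\int_\R\psi(t/\delta)\,
 \E e^{it(X-\mu)}\,e^{-it(m-\mu)}\,dt.
\]
By \eqref{charfn}, replacing $\E e^{it(X-\mu)}$ with $e^{-\sigma^2t^2/2}$
changes this by at most $C/(\delta\sigma^2)$. Since
$|1-\psi(t/\delta)|\le C|t|/\delta$, then replacing $\psi$ with $1$ changes
it by at most $C/(\delta\sigma^2)$ again. What remains is the Gaussian
density in \eqref{LCLT}.
\end{proof}

\section{Height-counting polynomials}\label{zeros}

Graphs in this section are finite and connected, without loops; parallel
edges are allowed, and two of them form a cycle. The {\it cycle space} is
the set of subsets of $E$ in which every vertex has even degree, a vector
space over $\Z/2\Z$ under symmetric difference. Given lengths $r_e\ge0$, we
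say as in the introduction that $(G,r)$ has mesh at most $D$ if all
$r_e\le D$ and the cycle space is spanned by cycles of total length at most
$2D$.

\begin{Lemma}\label{contract}
The property of having mesh at most $D$ is preserved when lengths are
decreased, and when a connected set $S$ of vertices is contracted to one
vertex, the edges within $S$ being deleted.
\end{Lemma}

\begin{proof}
The first statement is clear. For the second, deleting the edges within $S$
maps the cycle space of $G$ linearly to that of the contracted graph. The
map is onto, because a cycle through the new vertex can be closed up by a
path in $S$. The image of a cycle of length at most $2D$ is a disjoint union
of cycles of length at most $2D$.
\end{proof}

\begin{Remark}\label{bc}
Prescribing the heights on a connected set $S$ amounts to contracting $S$ to
the root and translating the weights of the edges that leave $S$. Thus the
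results below cover arbitrary boundary conditions outside any finite subset
of a planar lattice with connected complement. Moreover $W$ is unchanged
when a constant is added to $h$, so the root may be moved to any vertex.
Statements about $h(x)$ therefore apply to every difference $h(x)-h(x')$.
\end{Remark}

Now let each $w_e:\Z\to[0,\infty)$ be log-concave and supported in an
interval of length $r_e\in\Z$, and assume that $W$ does not vanish
identically. Write $\ip\zeta h=\sum_v\zeta_vh(v)$, and define
\[
 \PF(\zeta):=\sum_{h:\,h(o)=0}W(h)\,e^{\ip\zeta h},\qquad\zeta\in\C^V.
\]
With $\ell$ as in \eqref{elldef}, a {\it cosine product} is a function of
$y\in\R^V$ of the form
\[
 \prod_{j=1}^k\cos\ip y{f_j},\qquad k\ge0,\quad f_j\in\Z^V,\quad
 f_j(o)=0,\quad\max_v|f_j(v)|\le\ell.
\]

\begin{Theorem}\label{main}
Suppose that $(G,r)$ has mesh at most $D$. Then for every $\lambda\in\R^V$
the function $y\mapsto|\PF(\lambda+iy)|^2/\PF(\lambda)^2$ is a convex
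combination of cosine products. In particular
\begin{equation}\label{tube}
 \PF(\zeta)\ne0\qquad\text{whenever}\qquad
 \sum_{v\in V}|\Im\zeta_v|<\frac\pi{2\ell}.
\end{equation}
\end{Theorem}

\begin{Corollary}\label{inL}
If $y\in\R^V$ and $\sum_v|y_v|\le1$ then $\ip yh\in\LY(\pi/(2\ell))$. In
particular $P(z)\ne0$ for $z\ne0$ with $|\arg z|<\pi/(2\ell)$.
\end{Corollary}

\begin{proof}
Take $\lambda=sy$. Each factor $\cos(t\ip y{f_j})$ is positive and
nonincreasing for $0\le t<\pi/(2\ell)$, because $|\ip y{f_j}|\le\ell$.
\end{proof}

We shall reduce Theorem~\ref{main} to a statement about uniform measures.
Given integers $s_e\ge0$ and a parity $\epsilon_v\in\Z/2\Z$ for each
$v\ne o$, we call
\[
 \Omega=\bigl\{g\in\Z^V:\ g(o)=0,\ \ g(v)\equiv\epsilon_v\ (v\ne o),\ \
 |\nabla_eg|\le s_e\ (e\in E)\bigr\}
\]
a {\it Lipschitz set} on $(G,s)$. It is finite, possibly empty, and
$\Omega=-\Omega$. We put $S_\Omega(y):=\sum_{g\in\Omega}e^{i\ip yg}$.

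\begin{Proposition}\label{key}
If $(G,s)$ has mesh at most $D$ and $\Omega$ is a Lipschitz set on $(G,s)$,
then $S_\Omega$ is a finite sum of cosine products.
\end{Proposition}

For the proof, fix $g\in\Omega$. For $b\in\{\ell,-\ell\}$, call an edge $e$
with endpoints $u,v$ a {\it $b$-edge} if
\begin{equation}\label{bedge}
 |g(u)-b|+|g(v)-b|\le s_e.
\end{equation}
No edge is of both types: adding the two inequalities would give
$4\ell\le2s_e\le2D$, whereas $\ell>D/2$. Let $A=A(g)$ be the set of vertices
that can be reached from $o$ along edges of neither type.

\begin{Lemma}\label{onesign}
(a) $|g(v)|<\ell$ for all $v\in A$.

\noindent
(b) For each connected component $U$ of the subgraph induced on
$V\setminus A$ there is a unique $b_U\in\{\ell,-\ell\}$ such that every edge
leaving $U$ is a $b_U$-edge.
\end{Lemma}

\begin{proof}
(a) If an edge $e$ joins $u$ to $v$ and $g(u)<\ell\le g(v)$, then for
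$b=\ell$ the left side of \eqref{bedge} equals $|\nabla_eg|$, so $e$ is an
$\ell$-edge. The same holds with signs reversed. Since $g(o)=0$, a path from
$o$ along edges of neither type stays in $\{|g|<\ell\}$.

(b) Let $B$ be the set of edges leaving $U$; it is nonempty since $G$ is
connected. Each edge of $B$ joins $U$ to $A$, and so is of exactly one of
the two types. This gives a partition $B=B_+\cup B_-$. Suppose that both
parts are nonempty.

The set $V\setminus U$ is connected, because $A$ is connected and every
other component of $V\setminus A$ is adjacent to $A$. Choose an edge in
$B_+$ and an edge in $B_-$, and join their endpoints by a path in $U$ and a
path in $V\setminus U$. The resulting cycle meets $B_+$ exactly once. The
parity of $|\gamma\cap B_+|$ is a linear function of $\gamma$ on the cycle
space, so some cycle $\gamma$ with $\sum_{e\in\gamma}s_e\le2D$ meets $B_+$
an odd number of times. Every cycle meets $B$ an even number of times. Hence
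$\gamma$ contains an edge $e_+\in B_+$ and an edge $e_-\in B_-$.

List the values of $g$ in order around $\gamma$, inserting the value $\ell$
between the endpoints of $e_+$ and the value $-\ell$ between those of $e_-$.
By \eqref{bedge} and the definition of $\Omega$, the total variation of this
cyclic sequence is at most $\sum_{e\in\gamma}s_e\le2D$. Since the sequence
contains both $\ell$ and $-\ell$, its total variation is at least
$4\ell>2D$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
We argue by strong induction on $\sum_es_e$, over all graphs at once. For
$g\in\Omega$ define $Tg\in\Z^V$ by
\[
 Tg=g\ \text{ on }A(g),\qquad
 Tg=b_U\ \text{ on each component $U$ of }V\setminus A(g).
\]
By Lemma~\ref{onesign}, $|Tg|\le\ell$ everywhere and
$A(g)=\{|Tg|<\ell\}$. Clearly $T(-g)=-Tg$.

Fix $f=Tg^0$ with $g^0\in\Omega$. Then $f$ determines $A$, the components
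$U$, and the levels $b_U$. For each $U$ let $G_U$ be the graph obtained by
contracting the connected set $V\setminus U$ to a root. Let $\Omega_U(f)$ be
the Lipschitz set on $G_U$ with parities $\epsilon_v+\ell$ and bounds
\[
 s'_e:=s_e-|\nabla_ef|.
\]
For an edge inside $U$ we have $s'_e=s_e$. For an edge from $u\in A$ to $U$
we have $s'_e=s_e-|g^0(u)-b_U|$, so $0\le s'_e<s_e$ by \eqref{bedge} and
Lemma~\ref{onesign}(a). By Lemma~\ref{contract}, $(G_U,s')$ has mesh at most
$D$, and so the inductive hypothesis applies to $\Omega_U(f)$. We regard its
elements as functions on $V$ vanishing outside $U$.

We claim that
\begin{equation}\label{fibre}
 \{g\in\Omega:\ Tg=f\}
 =\Bigl\{f+\sum_Ug_U:\ g_U\in\Omega_U(f)\text{ for each }U\Bigr\}.
\end{equation}
Indeed, let $g$ be any integer function that agrees with $f$ on $A$, and put
$g_U=g-b_U$ on $U$. For an edge $e$ from $u\in A$ to $v\in U$, inequality
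\eqref{bedge} with $b=b_U$ says precisely that $|g_U(v)|\le s'_e$. This
proves the inclusion $\subset$. Conversely, let $g$ belong to the right side
of \eqref{fibre}. Then \eqref{bedge} holds with $b=b_U$ on every edge from
$A$ to $U$, and implies $|\nabla_eg|\le s_e$ there by the triangle
inequality. The remaining constraints are immediate, so $g\in\Omega$. Every
edge leaving $A$ is of one of the two types for $g$, so $A(g)\subset A$.
Since $g=g^0$ on $A$, the paths that reach the vertices of $A$ for $g^0$ do
so for $g$ as well. Thus $A(g)=A$ and $Tg=f$, which proves \eqref{fibre}.

It follows that
\[
 S_\Omega(y)=\sum_{f\in T\Omega}e^{i\ip yf}\prod_US_{\Omega_U(f)}(y),
\]
where the product is empty if $A=V$. The set $T\Omega$ is symmetric under
$f\mapsto-f$, and $\Omega_U(-f)=\Omega_U(f)$. Averaging over this symmetry
gives
\[
 S_\Omega(y)=\sum_{f\in T\Omega}\cos\ip yf\,\prod_US_{\Omega_U(f)}(y),
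\]
and the inductive hypothesis completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We have
\[
 |\PF(\lambda+iy)|^2=\sum_{h,h'}W(h)W(h')\,
 e^{\ip\lambda{h+h'}}\,e^{i\ip y{h-h'}}.
\]
Change variables to $u=h+h'$ and $g=h-h'$. These range over the pairs of
integer functions that vanish at $o$ and have the same parity at each
vertex. An edge with $\nabla_eu=n$ and $\nabla_eg=k$ contributes the factor
\[
 \omega_{e,n}(k):=w_e\Bigl(\frac{n+k}2\Bigr)\,w_e\Bigl(\frac{n-k}2\Bigr),
 \qquad k\equiv n\pmod2.
\]
This is even in $k$, vanishes for $|k|>r_e$, and by \eqref{lc} is
nonincreasing in $|k|$. Hence
\[
 \omega_{e,n}(k)=\sum_{s=0}^{r_e}c_{e,n}(s)\,\mathbf 1\{|k|\le s\},
\]
where $c_{e,n}(s)=\omega_{e,n}(s)-\omega_{e,n}(s+2)\ge0$ if $s\equiv n$, and
$c_{e,n}(s)=0$ otherwise. Let $\Omega(u,s)$ be the Lipschitz set with the
parities of $u$ and the bounds $s=(s_e)$. Then
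\[
 |\PF(\lambda+iy)|^2=\sum_u\ \sum_{s:\,0\le s_e\le r_e}
 e^{\ip\lambda u}\Bigl(\prod_ec_{e,\nabla_eu}(s_e)\Bigr)\,
 S_{\Omega(u,s)}(y),
\]
a sum with finitely many nonzero terms. Each $(G,s)$ has mesh at most $D$.
By Proposition~\ref{key} the right side is a nonnegative combination of
cosine products, and setting $y=0$ shows that the coefficients add up to
$\PF(\lambda)^2>0$. Finally, if $\sum_v|y_v|<\pi/(2\ell)$ then every cosine
product is strictly positive at $y$. This gives \eqref{tube}.
\end{proof}

\begin{Remark}\label{sharp}
(a) The angle $\pi/(2\ell)$ is of the best possible order in $D$. For a
single edge with $w$ the indicator function of $\{0,\dots,D\}$, the
polynomial $P$ vanishes at $e^{2\pi i/(D+1)}$. In this example $X$ is
uniform and $\sigma$ is of order $D$, so the condition $\sigma/D\to\infty$
for a CLT cannot be weakened either.

(b) Log-concavity cannot be omitted. On the vertices $0,\dots,n$ join $i$ to
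$i+1$ with weight $\mathbf 1\{|k|=1\}$ and to $i+2$ with weight
$\mathbf 1\{|k|=2\}$. The mesh is at most $4$, yet $h(n)-h(0)=\pm n$.

(c) We do not know whether the condition on cycles is needed, that is,
whether a bound on the $r_e$ alone implies a zero-free sector.
\end{Remark}

\section{Central limit theorems for height functions}\label{applications}

We keep the hypotheses of Theorem~\ref{main}.

\begin{Theorem}\label{heightclt}
(a) If $X=\ip yh$ with $\sum_v|y_v|\le1$, then $d(X)\le19\ell/\sigma$.

\noindent
(b) If $X=h(x)-h(x')$ for two vertices $x,x'$, then
\begin{equation}\label{both}
 d(X)\le\frac{19\,\ell}{\sigma}\qquad\text{and}\qquad
 d_{\rm loc}(X)\le\frac{C\ell}{\sigma^2}.
\end{equation}

\noindent
(c) Consider a sequence of models of bounded mesh, each with $k$ marked
vertices, and let $Y_n$ be the vector of heights at these vertices. If
$a_n\to\infty$ and the covariance matrix of $Y_n/a_n$ converges to $\Sigma$,
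then $(Y_n-\E Y_n)/a_n$ converges in distribution to the centered Gaussian
vector with covariance $\Sigma$.
\end{Theorem}

\begin{proof}
Part (a) follows from Corollary~\ref{inL} and Theorem~\ref{cltthm}, since
$58/\pi<19$. For (b), move the root to $x'$. The law of $X$ is log-concave
by Lemma~\ref{sheffield}, so Theorem~\ref{lcltthm} applies as well. For (c),
apply \eqref{charfn} at $t/a_n$ to each fixed linear combination of the
coordinates of $Y_n$. Its variance is $O(a_n^2)$, so the error is
$O(1/a_n)$.
\end{proof}

An integer-valued variable of bounded variance has an atom whose mass is
bounded below. The condition $\sigma\to\infty$ is therefore necessary for a
CLT in (b), and in each of the examples below the question of Gaussian
behavior reduces to that of delocalization.

\begin{Example}[Lipschitz functions]
Let $\Lambda$ be a finite subset of the triangular lattice with connected
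complement. Take $w(0)=1$, $w(\pm1)=\mathsf x\in(0,1]$, and $w=0$ elsewhere.
The level lines of $h$ form the loop $O(2)$ model with edge weight
$\mathsf x$, and $\mathsf x=1$ gives the uniform Lipschitz function. Here
$r_e=2$, so $D=3$ and $\ell=2$. For every boundary condition $P$ has no
zeros in $|\arg z|<\pi/4$, and \eqref{both} holds.

For $1/\sqrt2\le\mathsf x\le1$, with zero boundary condition, the variance
at the center of a ball of radius $n$ is of order $\log n$ \cite{GM,GL}.
Throughout this range we obtain the CLT and the LCLT, with
$d(X)=O((\log n)^{-1/2})$ and $d_{\rm loc}(X)=O(1/\log n)$. Similarly,
\eqref{both} holds for uniform $K$-Lipschitz functions on the square and
hexagonal lattices, with $\ell=2K+1$ and $\ell=3K+1$ respectively.
\end{Example}

\begin{Example}[The six-vertex model]
The six-vertex height function $H$ changes by $\pm1$ between neighboring
sites of $\Z^2$. A unit square has weight $\mathsf c$ if $H$ is constant
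along both of its diagonals. Otherwise $H$ changes along exactly one
diagonal, and the weight is $\mathsf a$ or $\mathsf b$ according to which.
Put $h=\lfloor H/2\rfloor$. As the parity of $H$ at each site is fixed, each
nearest-neighbor increment of $h$ takes two consecutive values. The weight
of a square is
\[
 \mathsf c\,(\mathsf a/\mathsf c)^{|k_1|}(\mathsf b/\mathsf c)^{|k_2|},
\]
where $k_1,k_2\in\{-1,0,1\}$ are the diagonal increments of $h$. If
$0<\mathsf a,\mathsf b\le\mathsf c$ this is a model \eqref{Wdef} with
log-concave weights, on the square lattice with its diagonals added. The
cycle space is spanned by triangles of length $1+1+2$, so $D=2$ and
$\ell=2$.

Thus \eqref{both} holds in every finite domain with connected complement and
for every boundary condition, including tilted and domain wall conditions.
The weights may even vary from square to square. For flat boundary
conditions and $\mathsf a,\mathsf b\le\mathsf c\le\mathsf a+\mathsf b$ the
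variance diverges \cite{GL} (see also \cite{DKMO}), and we obtain the CLT
and the LCLT.
\end{Example}

\begin{Example}[Subgraphs with prescribed degrees]
Let $\Gamma$ be a connected bipartite plane graph of maximum degree
$d_{\max}\ge2$. Choose a subgraph $M$ uniformly among those with prescribed
degrees at all vertices. Orient the edges from black to white. The
difference between $M$ and a fixed admissible subgraph is then a
divergence-free flow, and so defines a height function on the faces of
$\Gamma$. This is a model \eqref{Wdef} on the dual graph with $r_e=1$ and
$D=d_{\max}/2$. Hence the signed number of edges of $M$ crossed by a fixed
dual path satisfies \eqref{both}, with $\ell=\lfloor d_{\max}/4\rfloor+1$.
\end{Example}

In our last application the variance diverges for a reason that does not
depend on the interaction. On $\Z^2$ take one log-concave weight on the
horizontal edges and one on the vertical edges, each supported in an
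interval of length $r\ge1$, so that $\ell=r+1$. For a box $\Lambda$ let
$\T_\Lambda$ be the $\sigma$-field generated by the differences of heights
outside $\Lambda$. A {\it gradient Gibbs measure} is a law for the height
differences on $\Z^2$ whose conditional distribution in each box $\Lambda$,
given $\T_\Lambda$, is \eqref{Wdef} with the corresponding boundary
condition. It is {\it pure} if $\T:=\bigcap_\Lambda\T_\Lambda$ is trivial. If
it is translation invariant, its {\it slope} $\theta\in\R^2$ is defined by
$\E[h(x)-h(0)]=\theta\cdot x$. Sheffield \cite[Chapter 9]{Sheffield} showed
that there is a pure translation invariant gradient Gibbs measure for each
slope in the interior of the range allowed by the weights.

\begin{Theorem}\label{tilted}
In any pure translation invariant gradient Gibbs measure of slope
$\theta\notin\Z^2$, the variable $X=h(x)-h(0)$ satisfies \eqref{both}, and
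$\Var(X)\to\infty$ as $|x|\to\infty$. In particular the CLT and the LCLT
hold.
\end{Theorem}

\begin{proof}
For $\Lambda$ containing $0$ and $x$, the conditional law of $X$ given
$\T_\Lambda$ is log-concave and belongs to $\LY(\pi/(2\ell))$. As
$\Lambda\nearrow\Z^2$ it converges almost surely to the law of $X$, by the
backward martingale theorem and purity. Both properties pass to the limit
(Remark~\ref{standard}), and Theorems~\ref{cltthm} and \ref{lcltthm} give
\eqref{both}.

The divergence of the variance is a form of Sheffield's theorem that phases
of non-integer slope are rough; we include the argument. For $x\in\Lambda$
and any $v\notin\Lambda$ let
\[
 \xi_\Lambda(x):=h(x)-h(v)-\E[h(x)-h(v)\mid\T_\Lambda],
\]
which does not depend on $v$. For every $v\notin\Lambda$ we have
$\Var(h(v)-h(0))\ge\E\,\xi_\Lambda(0)^2$. It is therefore enough to show
that $\sup_\Lambda\E\,\xi_\Lambda(0)^2=\infty$.

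Suppose that the supremum is finite. If $\Lambda\subset\Lambda'$ then
$\xi_{\Lambda'}(x)-\xi_\Lambda(x)$ is $\T_\Lambda$-measurable, and so is
orthogonal to $\xi_\Lambda(x)$. Hence $\xi_\Lambda(x)$ converges in $L^2$,
along the directed set of all boxes, to a limit $\xi(x)$, whose law does not
depend on $x$. Because heights are integers, $e^{2\pi i\xi_\Lambda(x)}$ is
$\T_\Lambda$-measurable. So $e^{2\pi i\xi(x)}$ is $\T$-measurable, and is
thus a constant independent of $x$. On the other hand
\[
 \xi(x)-\xi(0)=h(x)-h(0)-\E[h(x)-h(0)\mid\T]=h(x)-h(0)-\theta\cdot x.
\]
It follows that $\theta\cdot x\in\Z$ for all $x\in\Z^2$, contrary to
hypothesis.
\end{proof}

\section{Further central limit theorems}\label{further}

Since our bounds are uniform they survive various limits. We give two kinds
of examples.

\subsection{Real heights and unbounded increments}

Let the heights now be real, with density proportional to \eqref{Wdef}. We
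assume that each $w_e:\R\to[0,\infty)$ is log-concave and supported in an
interval of length $r_e$, and that $\int W>0$. An example is the uniform
measure on real Lipschitz functions, or {\it hammock} model, considered by
Brascamp, Lieb and Lebowitz \cite{BLL}. Its delocalization on the
two-dimensional torus was proved in \cite{MP}.

\begin{Theorem}\label{real}
Suppose that $(G,r)$ has mesh at most $D$. If $X=\ip yh$ with
$\sum_v|y_v|\le1$, then $X\in\LY(\pi/D)$ and $d(X)\le10D/\sigma$. If
$X=h(x)$, its density differs almost everywhere by at most $CD/\sigma^2$
from the normal density with the same mean and variance.
\end{Theorem}

\begin{proof}
Restrict the heights to $\eps\Z$, and call the resulting variable $X_\eps$.
In units of $\eps$ this is an integer model of mesh at most $D/\eps$, so
$X_\eps\in\LY(\pi/(D+2\eps))$. The function $W$ is bounded, has bounded
support, and is continuous off the boundary of a convex set. Its Riemann
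sums therefore converge, and $X_\eps\to X$ in distribution as $\eps\to0$.
The first assertions follow from Remark~\ref{standard} and
Theorem~\ref{cltthm}. For the last, sum the local estimate \eqref{both} for
$X_\eps/\eps$ over the points of $\eps\Z$ in an interval $I$, and let
$\eps\to0$. This shows that $\Prob\{X\in I\}$ differs from its Gaussian
value by at most $CD|I|/\sigma^2$.
\end{proof}

Next we allow unbounded increments. Let $w_e=e^{-U}$ on every edge of
$\Z^2$, where $U:\R\to\R$ is even and convex. The heights may be integer or
real. Let $X_n=h(0)$ in the box $\{-n,\dots,n\}^2$ with zero boundary
condition, and let $\sigma_n^2=\Var(X_n)$.

\begin{Theorem}\label{super}
Suppose that $U(k)/k^2\to\infty$ as $k\to\infty$ and that
$\liminf_n\sigma_n^2/\log n>0$. Then $d(X_n)\to0$. For real heights and
$U(k)=\beta|k|^p$ both hypotheses hold for all $\beta>0$ and $p>2$.
\end{Theorem}

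\begin{proof}
The law of $\nabla_eh$ is proportional to $e^{-U(k)}q(k)$, where $q$ is the
law of the same difference when the edge $e$ is deleted. The function $q$ is
even. It is also log-concave, by Lemma~\ref{sheffield} and truncation, or by
Pr\'ekopa's theorem \cite{Prekopa} in the real case. So $q$ is nonincreasing
in $|k|$, and
\begin{equation}\label{dom}
 |\nabla_eh|\text{ is stochastically smaller than }|\eta|,
\end{equation}
where $\eta$ has law proportional to $e^{-U}$. By the growth of $U$ we can
choose positive integers $K_n=o(\sqrt{\log n})$ with
$n^2\Prob\{|\eta|>K_n\}\to0$. The event $B_n$ that $|\nabla_eh|\le K_n$ for
all $e$ then has probability tending to $1$.

Conditioned on $B_n$, the model has log-concave weights and mesh at most
$4K_n$, and $X_n$ still has mean zero. Since $X_n$ is symmetric and
log-concave, $\E X_n^4\le C(1+\sigma_n^4)$; in the integer case this follows
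from Lemma~\ref{maxlemma}, and the real case is standard. By the
Cauchy-Schwarz inequality the conditional variance of $X_n$ is
$(1+o(1))\sigma_n^2$. Theorem~\ref{heightclt} or \ref{real} now gives
$d(X_n)\le CK_n/\sigma_n+o(1)\to0$.

For real heights and $U=\beta|k|^p$ the lower bound on the variance is the
classical one of \cite{BLL}. Let $\psi(v)=\max\{0,\log(n/(1+|v|))\}$ and
$S=\sum_eU'(\nabla_eh)\nabla_e\psi$. Integration by parts gives
$\E[X_nS]=\psi(0)=\log n$ and, with \eqref{dom},
\[
 \E S^2=\sum_e\E[U''(\nabla_eh)]\,(\nabla_e\psi)^2
 \le C\,\E[U''(\eta)]\log n.
\]
Now use $\sigma_n^2\ge(\E[X_nS])^2/\E S^2$.
\end{proof}

\subsection{Particle fluctuations in a quantum chain}

For free fermions the number of particles in a region satisfies a CLT and an
LCLT whenever its variance diverges, by the theorems of Costin and Lebowitz
\cite{CL} and Forrester and Lebowitz \cite{FL}. These rest on the
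determinantal structure. In one dimension we can allow a repulsion of any
strength. Consider spinless fermions on $\{1,\dots,L\}$ with Hamiltonian
\[
 \mathcal H=-\sum_{i=1}^{L-1}t_i\,(c_i^*c_{i+1}+c_{i+1}^*c_i)
 +\sum_{i=1}^{L-1}J_i\,n_in_{i+1}+\sum_{i=1}^Lv_i\,n_i,
\]
where $n_i=c_i^*c_i$, $t_i\ge0$, $J_i\ge0$ and $v_i\in\R$. This is
equivalent to an antiferromagnetic XXZ chain with arbitrary inhomogeneous
couplings and longitudinal fields.

\begin{Theorem}\label{quantum}
In the state $\Tr(e^{-\beta\mathcal H}\,\cdot\,)/\Tr e^{-\beta\mathcal H}$
on Fock space, and in its limit as $\beta\to\infty$, the number $X$ of
particles in any interval belongs to $\LY(\pi/4)$ and satisfies
\eqref{both} with $\ell=2$.
\end{Theorem}

\begin{proof}
We may assume $L\ge2$. Let $\eps=\beta/N$ and
$T_i=e^{-\eps J_in_in_{i+1}}+\eps t_i(c_i^*c_{i+1}+c_{i+1}^*c_i)$. By the
Lie product formula,
\[
 e^{-\beta\mathcal H}=\lim_{N\to\infty}
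 \bigl(T_1\cdots T_{L-1}\,e^{-\eps\sum_iv_in_i}\bigr)^N.
\]
Label the occupation basis by the heights $h_i=n_1+\dots+n_i$,
$0\le i\le L$. The operator $T_i$ changes only $h_i$. Its matrix element for
$h_i\to h_i'$ is
\[
 w_i(h_i'-h_i)\,\widetilde w_i(h_{i+1}-h_{i-1}),
\]
where $w_i$ takes the values $\eps t_i,1,\eps t_i$ at $-1,0,1$ and
$\widetilde w_i$ takes the values $1,1,e^{-\eps J_i}$ at $0,1,2$. For large
$N$ both are log-concave.

Thus each factor $T_i$ corresponds to a quadrilateral with corners
$h_{i-1},h_i,h_{i+1},h_i'$. Its sides carry the constraints that occupation
numbers lie in $\{0,1\}$, and its diagonals carry $w_i$ and
$\widetilde w_i$. The potentials $v_i$ only modify the weights of sides. In
the trace these quadrilaterals tile a sphere, whose poles are the conserved
heights $h_0$ and $h_L$. The cycle space is therefore spanned by triangles
of length $4$, and the mesh is at most $2$. The number of particles in an
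interval is a height difference, so for each large $N$ its law is
log-concave and belongs to $\LY(\pi/4)$. Both properties survive the limits
$N\to\infty$ and $\beta\to\infty$, and Theorems~\ref{cltthm} and
\ref{lcltthm} apply.
\end{proof}

\appendix
\section{Log-concavity}\label{app}

The first lemma is essentially due to Sheffield \cite[Chapter 8]{Sheffield}.
We derive it from the four functions theorem \cite{AD}, in the following
form. If $W\ge0$ on $\Z^V$ satisfies
$W(h)W(h')\le W(h\vee h')W(h\wedge h')$, then for finite sets
$A,B\subset\Z^V$ we have $W(A)W(B)\le W(A\vee B)W(A\wedge B)$. Here
$W(A)=\sum_{h\in A}W(h)$, and $A\vee B$ and $A\wedge B$ are the sets of
pointwise maxima and minima of an element of $A$ and an element of $B$.

\begin{Lemma}\label{sheffield}
On any finite connected graph with finitely supported log-concave weights,
the law of $h(x)-h(x')$ is log-concave.
\end{Lemma}

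\begin{proof}
Consider $W$ on all of $\Z^V$. The increments of $h\vee h'$ and
$h\wedge h'$ along an edge lie between those of $h$ and $h'$ and have the
same sum, so $W$ satisfies the hypothesis above by \eqref{lc}. For $i\le j$
let
\begin{align*}
 A&=\{h:\ W(h)>0,\ h(x')=0,\ h(x)=j+1\},\\
 B&=\{h:\ W(h)>0,\ h(x')=1,\ h(x)=i\}.
\end{align*}
The pair $(h(x'),h(x))$ equals $(1,j+1)$ on $A\vee B$ and $(0,i)$ on
$A\wedge B$. Since $W$ is invariant under adding constants, we get
$p_{j+1}\,p_{i-1}\le p_j\,p_i$.
\end{proof}

The second lemma is standard.

\begin{Lemma}\label{maxlemma}
Let $(p_m)$ be the log-concave law of $X$, with largest term $M=p_{m_0}$.
Then $M\le C/\sigma$ and $\E(X-m_0)^4\le C(1+\sigma^4)$.
\end{Lemma}

\begin{proof}
Let $J=\lceil2/M\rceil\le3/M$. Since the sequence is unimodal with sum $1$,
we have $p_{m_0\pm J}\le M/2$. Log-concavity then gives
$p_{m_0+j}\le2M\,2^{-|j|/J}$ for all $j$. Hence
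$\sigma^2\le\E(X-m_0)^2\le C/M^2$ and $\E(X-m_0)^4\le C/M^4$. Finally,
$M\ge c/(1+\sigma)$ by Chebyshev's inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} R. Ahlswede and D. E. Daykin, An inequality for the weights of
two families of sets, their unions and intersections, {\it Z. Wahrsch. Verw.
Gebiete} {\bf 43} (1978).

\bibitem{ASW} J. Aru, A. Sep\'ulveda and W. Werner, On bounded-type thin
local sets of the two-dimensional Gaussian free field, {\it J. Inst. Math.
Jussieu} {\bf 18} (2019).

\bibitem{BPR} R. Bauerschmidt, J. Park and P.-F. Rodriguez, The discrete
Gaussian model, I. Renormalisation group flow at high temperature,
{\it Ann. Probab.} {\bf 52} (2024).

\bibitem{Bender} E. A. Bender, Central and local limit theorems applied to
asymptotic enumeration, {\it J. Combin. Theory Ser. A} {\bf 15} (1973).

\bibitem{BLL} H. J. Brascamp, E. H. Lieb and J. L. Lebowitz, The statistical
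mechanics of anharmonic lattices, {\it Bull. Inst. Internat. Statist.}
{\bf 46} (1975).

\bibitem{Canfield} E. R. Canfield, Application of the Berry-Ess\'een
inequality to combinatorial estimates, {\it J. Combin. Theory Ser. A}
{\bf 28} (1980).

\bibitem{CP} O. Cohen-Alloro and R. Peled, Rarity of extremal edges in
random surfaces and other theoretical applications of cluster algorithms,
{\it Ann. Appl. Probab.} {\bf 30} (2020).

\bibitem{CL} O. Costin and J. L. Lebowitz, Gaussian fluctuation in random
matrices, {\it Phys. Rev. Lett.} {\bf 75} (1995).

\bibitem{DKMO} H. Duminil-Copin, A. Karrila, I. Manolescu and M. Oulamara,
Delocalization of the height function of the six-vertex model, {\it J. Eur.
Math. Soc.} {\bf 26} (2024).

\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and
I. Manolescu, Gaussian free field convergence of the six-vertex model with
$-1\le\Delta\le-\frac12$, preprint (2026).

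\bibitem{Evertz} H. G. Evertz, M. Hasenbusch, M. Marcu, K. Pinn and
S. Solomon, Stochastic cluster algorithms for discrete Gaussian (SOS)
models, {\it Phys. Lett. B} {\bf 254} (1991).

\bibitem{Feller} W. Feller, {\it An Introduction to Probability Theory and
Its Applications}, Vol. II, 2nd ed., Wiley, 1971.

\bibitem{FL} P. J. Forrester and J. L. Lebowitz, Local central limit theorem
for determinantal point processes, {\it J. Stat. Phys.} {\bf 157} (2014).

\bibitem{GOS} G. Giacomin, S. Olla and H. Spohn, Equilibrium fluctuations
for $\nabla\varphi$ interface model, {\it Ann. Probab.} {\bf 29} (2001).

\bibitem{GMT} A. Giuliani, V. Mastropietro and F. L. Toninelli, Height
fluctuations in interacting dimers, {\it Ann. Inst. H. Poincar\'e Probab.
Statist.} {\bf 53} (2017).

\bibitem{GL} A. Glazman and P. Lammers, Delocalisation and continuity in 2D:
loop $O(2)$, six-vertex, and random-cluster models, {\it Comm. Math. Phys.}
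{\bf 406} (2025).

\bibitem{GM} A. Glazman and I. Manolescu, Uniform Lipschitz functions on the
triangular lattice have logarithmic variations, {\it Comm. Math. Phys.}
{\bf 381} (2021).

\bibitem{Harper} L. H. Harper, Stirling behavior is asymptotically normal,
{\it Ann. Math. Statist.} {\bf 38} (1967).

\bibitem{HL} O. J. Heilmann and E. H. Lieb, Theory of monomer-dimer systems,
{\it Comm. Math. Phys.} {\bf 25} (1972).

\bibitem{IS} D. Iagolnitzer and B. Souillard, Lee-Yang theory and normal
fluctuations, {\it Phys. Rev. B} {\bf 19} (1979).

\bibitem{Kenyon} R. Kenyon, Dominos and the Gaussian free field, {\it Ann.
Probab.} {\bf 29} (2001).

\bibitem{Lammers} P. Lammers, Height function delocalisation on cubic planar
graphs, {\it Probab. Theory Related Fields} {\bf 182} (2022).

\bibitem{LPRS} J. L. Lebowitz, B. Pittel, D. Ruelle and E. R. Speer, Central
limit theorems, Lee-Yang zeros, and graph-counting polynomials, {\it J.
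Combin. Theory Ser. A} {\bf 141} (2016); arXiv:1408.4153.

\bibitem{LY} T. D. Lee and C. N. Yang, Statistical theory of equations of
state and phase transitions. II, {\it Phys. Rev.} {\bf 87} (1952).

\bibitem{MS} M. Michelen and J. Sahasrabudhe, Central limit theorems and the
geometry of polynomials, arXiv:1908.09020.

\bibitem{MP} P. Mi{\l}o\'s and R. Peled, Delocalization of two-dimensional
random surfaces with hard-core constraints, {\it Comm. Math. Phys.}
{\bf 340} (2015).

\bibitem{NS} A. Naddaf and T. Spencer, On homogenization and scaling limit
of some gradient perturbations of a massless free field, {\it Comm. Math.
Phys.} {\bf 183} (1997).

\bibitem{Prekopa} A. Pr\'ekopa, On logarithmic concave measures and
functions, {\it Acta Sci. Math. (Szeged)} {\bf 34} (1973).

\bibitem{Rog} W. Rogosinski, \"Uber positive harmonische Entwicklungen und
typisch-reelle Potenzreihen, {\it Math. Z.} {\bf 35} (1932).

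\bibitem{SS} S. Shao and K. Shi, Coupling independence implies
zero-freeness, arXiv:2610.12456.

\bibitem{Sheffield} S. Sheffield, {\it Random Surfaces}, Ast\'erisque
{\bf 304} (2005).

\bibitem{Timar} \'A. Tim\'ar, Boundary-connectivity via graph theory,
{\it Proc. Amer. Math. Soc.} {\bf 141} (2013).

\bibitem{Wagner} D. G. Wagner, Weighted enumeration of spanning subgraphs
with degree constraints, {\it J. Combin. Theory Ser. B} {\bf 99} (2009);
arXiv:0803.1659.

\bibitem{Wu} W. Wu, A central limit theorem for square ice, preprint (2022).

\end{thebibliography}

\end{document}
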